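\documentclass[a4paper,12pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{geometry}

\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{defi}[equation]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\HH}{HH}

\title{\bf A topological triangulated category over a field need not be algebraic.}
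\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Over every field $\K$ of positive characteristic we construct a proper $\K$-linear triangulated category, with a full exceptional collection, which is the homotopy category of a stable $\infty$-category and has no dg-enhancement over any ring. This is a case of a general theorem, which uses topological Hochschild homology to separate enhancements over two different base rings. We deduce that stable $\infty$-categories and pretriangulated dg-categories over $\K$ give the same $\K$-linear triangulated categories if and only if $\K$ is algebraic over $\Q$. In positive characteristic we find infinitely many distinct classes of $\K$-linear triangulated categories between the algebraic and the topological ones.
\end{abstract}

\tableofcontents

\newpage
\section{Introduction}

A triangulated category usually arises by forgetting part of a richer structure, and two such structures are in common use. One is that of a pretriangulated dg-category, due to A.I.Bondal-M.Kapranov \cite{BK}. The other is that of a stable $\infty$-category, due to J.Lurie \cite{HA}. Triangulated categories obtained in the first way are called algebraic, and those obtained in the second way topological. The dg-nerve relates the two: G.Faonte \cite{Fa} showed that the nerve of a pretriangulated dg-category $\mathcal{D}$ over a field $\K$ is stable, and that there is an equivalence of triangulated categories
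\[
H^0(\mathcal{D})\simeq h(N_{dg}(\mathcal{D})).
\]

This paper is about the converse. The homotopy category of finite spectra is topological and not algebraic, because twice the identity of the mod $2$ Moore spectrum is not zero. S.Schwede \cite{Sch1,Sch2} developed this observation into an invariant, the $n$-order, which also works at odd primes. These obstructions say nothing about a category which is linear over a field, since there every integer is either zero or invertible. In fact a $\Q$-linear topological triangulated category is always algebraic \cite{Sch1}. In characteristic $p$ there are stable $\infty$-categories with $\F_p$-linear homotopy category which are not dg-nerves, for instance modules over Morava $K$-theory. But in that example the triangulated category is still algebraic, for another choice of enhancement. So the question remains whether a $\K$-linear triangulated category which comes from a stable $\infty$-category also comes from a dg-category, and whether the latter can be taken over $\K$. We answer both questions for every field.
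\begin{itemize}
\item Over every field $\K$ of positive characteristic there is a $\K$-linear topological triangulated category which is not algebraic (Corollary \ref{charp}).
\item Let $\Lambda\to\K$ be a homomorphism from a commutative ring to a field. All $\K$-linear topological triangulated categories have a dg-enhancement over $\Lambda$ if and only if $\K$ has characteristic zero and the image of $\Lambda$ consists of algebraic numbers (Corollary \ref{class}). In particular this fails for $\Lambda=\K=\mathbb{C}$.
\item In positive characteristic, the Postnikov truncations of the sphere spectrum define infinitely many distinct classes of $\K$-linear triangulated categories between the algebraic and the topological ones (Corollary \ref{charp}).
\end{itemize}
All our examples are proper, have a full exceptional collection, and admit a faithful exact functor to the derived category of a smooth projective variety. They come from one statement, Theorem \ref{main}. Let $R\to\K\leftarrow\Lambda$ be maps from connective $E_\infty$-rings, and assume that the map of topological Hochschild homology groups
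\[
\THH_j(\Lambda;\K)\to\THH_j(\K/R)
\]
is nonzero for some $j>0$. Then some $\K$-linear triangulated category has an enhancement over $R$ and none over $\Lambda$.

In Section 2 we glue two copies of the derived category of a finite dimensional $\K$-algebra along a functor $\Phi$ which is only $R$-linear. The homotopy category of the result is in general not $\K$-linear. We give a condition under which it is. The condition is phrased in terms of ghosts, that is, natural transformations which vanish on every object.

In Section 3 we construct $\Phi$ from the product of two Hochschild cohomology classes. The first is defined on an algebra which lifts to $\Lambda$. It is nonzero over $\K$ and becomes zero over $R$. The second is the top class of a projective space, and we show that it is a composition of many ghosts. The product is the obstruction to forming the convolution of a three term complex of bimodules. Because of the first class the convolution $\Phi$ exists over $R$ and not over $\Lambda$. Because of the second class it satisfies the condition of Section 2.

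In Section 4 we check the hypothesis on topological Hochschild homology in the cases of interest, prove the positive result for fields algebraic over $\Q$, and prove the main theorem and its corollaries.
\vspace{5 mm}

We end by placing these results among earlier work; see \cite{CS} for a survey. Triangulated categories with no enhancement at all were found by F.Muro-S.Schwede-N.Strickland \cite{MSS}, by A.Rizzardo-M.Van den Bergh \cite{RV} over fields of characteristic zero, and by C.Zhang \cite{Zh} over any commutative ring. Categories with several enhancements appear in \cite{PP,RSV}. None of these separates the two kinds of enhancement over a field, and we know of no earlier example which does. Several of our ingredients have a history. Gluing along a functor which does not lift is the method of \cite{RV}. Hochschild classes whose degree exceeds the dimension of a variety were used in \cite{RVN} to construct a functor which is not of Fourier-Mukai type. V.Vologodsky \cite{Vol} gave a functor between derived categories over $\F_p$ which has a dg-lift over $\Z$ and none over $\F_p$; our Corollary \ref{functor} gives one which lifts to the nerves and has no dg-lift even over $\Z$. D.Dugger-B.Shipley \cite{DS} used the kernel of the map from Hochschild cohomology over $\Z$ to topological Hochschild cohomology to find distinct dg-algebras with equivalent ring spectra. The description of topological Hochschild theory by diagrams of free modules goes back to T.Pirashvili-F.Waldhausen \cite{PW}. Our arguments with ghosts are modelled on \cite{Chr,BV,Rou}.

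\newpage
\section{Enhancements and gluing}

\subsection{Enhancements over a base ring}

By a base ring we mean a connective $E_\infty$-ring. Examples are the ordinary commutative rings, the sphere spectrum $\Sp$, and its truncations
\[
\Sp_m=\tau_{\le m}\Sp,\qquad \Sp_0=\Z.
\]
The letter $\K$ denotes a field. Tensor products are derived, and they are over $\K$ when no ring is indicated. For an associative ring spectrum $A$ we write $D(A)$ for the $\infty$-category of left modules and $\Perf(A)$ for its compact objects. We write $\hom$ for mapping spectra, $\Hom=\pi_0\hom$, and $h(\C)$ for the homotopy category of $\C$. Triangulated categories to be enhanced are essentially small. A linear structure on a triangulated category is always required to make the shift functor linear.

\begin{defi}[Enhancement]
Let $R$ be a base ring. An $R$-linear stable $\infty$-category is a full stable subcategory of a presentable $\infty$-category tensored over $D(R)$. An enhancement over $R$ of a $\pi_0R$-linear triangulated category $\T$ is an $R$-linear stable $\infty$-category $\C$ with a $\pi_0R$-linear exact equivalence $\T\simeq h(\C)$. We call $\T$ topological if it has an enhancement over $\Sp$, and algebraic if it has one over $\Z$.
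\end{defi}

\begin{rem}\label{dg}
The mapping spectra of an $R$-linear stable $\infty$-category are $R$-modules, and composition is $R$-bilinear. Every small stable $\infty$-category is $\Sp$-linear. If $R$ is an ordinary ring, then $\T$ has an enhancement over $R$ exactly when it is $R$-linearly equivalent to $H^0$ of a pretriangulated dg-category over $R$. This is the theorem of L.Cohn \cite{Coh} for idempotent complete categories, and the general case follows by passing to full subcategories.
\end{rem}

We call a $\K$-linear triangulated category proper if $\bigoplus_j\Hom(Z,Z'[j])$ is finite dimensional for all objects $Z$ and $Z'$.

\subsection{Kernels and ghosts}

A finite dimensional $\K$-algebra $A$ is called directed if it has a complete set of orthogonal idempotents $e_1,\dots,e_k$ with $e_iAe_i=\K$ and $e_iAe_j=0$ for $i<j$. Opposites and tensor products of directed algebras are directed. A directed algebra has finite global dimension, and the modules $Ae_i$, suitably ordered, form a full exceptional collection in $h(\Perf(A))$.

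\begin{defi}[Kernel]
Let $R\to\K$ be a map from a base ring and let $A$ be a directed algebra. An $R$-kernel on $A$ is an object $F$ of $D(A\otimes_RA^{op})$. We identify it with the $R$-linear colimit preserving endofunctor
\[
X\mapsto F(X)=F\otimes_AX
\]
of $D(A)$.
\end{defi}

Thus $\K$-kernels are complexes of ordinary bimodules, and the identity functor is the kernel $A$. By a bimodule we always mean a finite dimensional $A\otimes A^{op}$-module in degree zero. Every $\K$-kernel is an $R$-kernel by restriction of scalars. A morphism of $\K$-kernels is called $R$-null if it is zero as a morphism of $R$-kernels.

\begin{defi}[Ghost]
A morphism of kernels $\nu:F\to G$ is a ghost if $\nu_X:F(X)\to G(X)$ is zero in $h(D(A))$ for every $X\in\Perf(A)$.
\end{defi}

The composition of a ghost with any morphism is a ghost. We will use the following form of the ghost lemma.

\begin{lem}\label{ghost}
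Let $\nu_i:F_{i-1}\to F_i$, for $1\le i\le r$, be morphisms of kernels. Let $X$ be a module with a filtration having $r$ graded pieces, and suppose that every $\nu_i$ vanishes on every graded piece. Then $\nu_r\cdots\nu_1$ vanishes on $X$.
\end{lem}
\begin{proof}
Let $X'\to X\to X''$ be the cofiber sequence in which $X''$ is the last graded piece. Since $\nu_1$ vanishes on $X''$, the map $F_0(X)\to F_1(X)$ factors through $F_1(X')$. By induction $\nu_r\cdots\nu_2$ vanishes on $X'$.
\end{proof}

\subsection{Linear structures on a glued category}

\begin{defi}[Gluing]
Let $F$ be an $R$-kernel on $A$. We denote by $\C_F$ the $\infty$-category of triples
\[
Z=(X,Y,f),\qquad X,Y\in\Perf(A),\qquad f:F(X)\to Y.
\]
\end{defi}

This is a full stable subcategory of the modules over the triangular matrix $R$-algebra defined by $F$, so it is $R$-linear. Its mapping spectra are
\begin{equation}\label{hom}
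\hom_{\C_F}(Z,Z')=\fib\big(\hom(X,X')\oplus\hom(Y,Y')\to\hom(F(X),Y')\big).
\end{equation}
The objects $(0,Y,0)$ and the objects $(X,0,0)$ form two copies of $\Perf(A)$, and the cofiber sequences
\[
(0,Y,0)\to Z\to(X,0,0)
\]
make them into a semiorthogonal decomposition. A morphism of kernels $v:F'\to F$ gives an $R$-linear exact functor
\[
v^*:\C_F\to\C_{F'},\qquad (X,Y,f)\mapsto(X,Y,f\circ v_X).
\]

\begin{prop}\label{linear}
Let $u:\Psi_1\to\Psi_2$ be a morphism of $\K$-kernels and $v:\Psi_2\to\Phi$ a morphism of $R$-kernels. Suppose that the two canonical morphisms
\[
\Phi\to\cone(vu),\qquad\cone(vu)\to\cone(v)
\]
are ghosts. Then:
\begin{enumerate}
\item The $\pi_0R$-linear structure of $h(\C_\Phi)$ extends to a $\K$-linear structure, for which both projections $Z\mapsto X$ and $Z\mapsto Y$ are $\K$-linear.
\item The functor $v^*:h(\C_\Phi)\to h(\C_{\Psi_2})$ is faithful.
\item The functor $\Phi:h(\Perf(A))\to h(D(A))$ is $\K$-linear.
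\end{enumerate}
\end{prop}
\begin{proof}
Fix $Z,Z'\in\C_\Phi$. Put $E=\Hom(Z,Z')$, and let $E_i$ be the group of morphisms between the images of $Z$ and $Z'$ in $h(\C_{\Psi_i})$. Put $N_1=\cone(vu)$ and $N_2=\cone(v)$. Formula (\ref{hom}) gives exact sequences, compatible with $u$,
\[
\Hom(N_i(X),Y'[-1])\to E\to E_i\to\Hom(N_i(X),Y').
\]
The first map factors through precomposition with $\Phi(X)\to N_i(X)$, which is zero. Hence $E\to E_i$ is injective for $i=1,2$. This proves (2).

The composition $E_2\to E_1\to\Hom(N_1(X),Y')$ factors through precomposition with $N_1(X)\to N_2(X)$, which is also zero. So the image of $E_2$ in $E_1$ is contained in the image of $E$. The opposite inclusion is clear, and therefore
\[
E\simeq\operatorname{Im}(u^*:E_2\to E_1).
\]
The functor $u^*$ is $\K$-linear, so this image is a $\K$-subspace of $E_1$. Thus there is a unique $\K$-linear structure on $h(\C_\Phi)$ for which the faithful exact functor $(vu)^*$ is $\K$-linear. This functor is $\pi_0R$-linear and commutes with the projections, which proves (1).

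For $\lambda\in\K$, multiplication by $\lambda\otimes1-1\otimes\lambda\in\pi_0(\K\otimes_R\K)$ is a natural endomorphism of $R$-kernels. It is zero on $\Psi_2$. On $\Phi$ it therefore factors through the ghost $\Phi\to N_2$. This says that $\Phi(\lambda\cdot Id_X)=\lambda\cdot Id_{\Phi(X)}$ for all perfect $X$, which is (3).
\end{proof}

\newpage
\section{Construction of the gluing functor}

In this section we fix maps from base rings $R\to\K\leftarrow\Lambda$, and we put $\Gamma=\K\otimes_R\K$. Recall that
\[
\THH(\K/R)=\K\otimes_\Gamma\K,\qquad\THH(\Lambda;\K)=\K\otimes_{\K\otimes_\Sp\Lambda}\K.
\]
The ring map $\K\otimes_\Sp\Lambda\to\Gamma$ induces a $\K$-linear map from the second to the first. We assume throughout the section that
\begin{equation*}\tag{$\ast$}
\THH_j(\Lambda;\K)\to\THH_j(\K/R)\ \text{ is nonzero for some }j>0.
\end{equation*}
We say that a $\K$-algebra $A$ lifts to $\Lambda$ if $A\simeq\K\otimes_\Lambda\tilde A$ for an associative $\Lambda$-algebra $\tilde A$. We call an $A$-bimodule induced if it has the form $Y\otimes A$ for a finite dimensional left $A$-module $Y$. The diagonal bimodule always embeds in an induced one, by the map
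\begin{equation}\label{emb}
A\to\Hom_\K(A,A)=A^*\otimes A,\qquad y\mapsto(x\mapsto xy).
\end{equation}

\subsection{A Hochschild class which vanishes over $R$}

An element $\gamma\in\pi_{-j}\hom_\Gamma(\K,\K)$ is an $R$-linear natural transformation $Id\to Id[j]$ on $D(\K)$. It can be applied pointwise to a diagram $X$ in $D(\K)$, and then gives a class $\gamma_X\in\Ext^j(X,X)$ in the category of diagrams.

\begin{lem}\label{poset}
There exist $j>0$, an element $\gamma\in\pi_{-j}\hom_\Gamma(\K,\K)$, a finite poset $Q$ with a greatest element, and a diagram $\tilde X:Q\to D(\Lambda)$ of finite free modules, such that $\gamma_X\ne0$ for $X=\K\otimes_\Lambda\tilde X$.
\end{lem}
\begin{proof}
The $\K$-linear dual of the map in $(\ast)$ is the restriction
\[
\pi_{-j}\hom_\Gamma(\K,\K)\to\pi_{-j}\hom_{\K\otimes_\Sp\Lambda}(\K,\K).
\]
The target is the group of natural transformations $F\to F[j]$, where $F=\K\otimes_\Lambda-$ is the base change functor from $D(\Lambda)$ to $D(\K)$, and the map sends $\gamma$ to $\gamma_F$. Choose $\gamma$ with $\gamma_F\ne0$.

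Let $\mathcal{V}\subset D(\Lambda)$ be the full subcategory of finite free modules. It freely generates the connective modules under sifted colimits, and $D(\Lambda)$ is the stabilization of these \cite[\S7.2.2, \S1.4.4]{HA}. Hence restriction to $\mathcal{V}$ is fully faithful on colimit preserving functors $D(\Lambda)\to D(\K)$. Every small $\infty$-category is a localization of a poset \cite{BaK}, so we can choose a localization functor $\tilde X':Q'\to\mathcal{V}$ with $Q'$ a poset. Restriction along it is again fully faithful. Therefore $\gamma_{X'}\ne0$, where $X'=F\tilde X'$.

Now $X'$ is a diagram of finite dimensional vector spaces, and $\Ext^*(X',X')$ is computed by the standard complex with terms
\[
\prod_{q_0<\dots<q_i}\Hom_\K(X'_{q_0},X'_{q_i}).
\]
This is the dual of a chain complex whose terms are the corresponding direct sums. So $\gamma_{X'}$ pairs nontrivially with some cycle. That cycle is supported on a finite subposet, and the restriction of $\gamma_{X'}$ to this subposet is nonzero. To obtain $Q$ and $\tilde X$, adjoin a new greatest element and send it to the zero module.
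\end{proof}

Fix such $Q$ and $X$. Let $B$ be the incidence algebra of $Q$, so that $D(B)=\Fun(Q,D(\K))$, and consider the functor
\[
i:D(\K)\to D(B),\qquad V\mapsto X\otimes V.
\]
For $k=R$ or $k=\K$ we write $\Nat_k$ for the spectrum of $k$-linear natural transformations. Then $\Nat_\K(i,i)=\hom_B(X,X)$. There are two maps
\[
\ell,\rho:\hom_\Gamma(\K,\K)\to\Nat_R(i,i),\qquad\ell(\gamma)_V=\gamma_{X\otimes V},\qquad\rho(\gamma)_V=X\otimes\gamma_V.
\]

\begin{lem}\label{diff}
There exist $m>0$ and $\gamma\in\pi_{-m}\hom_\Gamma(\K,\K)$ such that $\ell(\gamma)-\rho(\gamma)$ is the image of a nonzero class $\xi\in\Ext^m_B(X,X)$.
\end{lem}
\begin{proof}
Put $H=\K\otimes_\Gamma\K$. It is connective and $\pi_0H=\K$. The $R$-linear colimit preserving functors $D(\K)\to D(B)$ form the $\Gamma$-linear $\infty$-category $\mathcal{E}=\Fun(Q,D(\Gamma))$. The functor $i$ corresponds to the object $X$, which is a $\K$-module in $\mathcal{E}$. So
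\[
E=\Nat_R(i,i)=\hom_{\mathcal{E}}(X,X)
\]
is an $H$-module, through the actions of $\K$ on the source and on the target. In the same way $\hom_\Gamma(\K,\K)$ is an $H$-module.

Let $X_1,X_2\in\mathcal{E}$ be the base changes of the diagram $X$ along the two unit maps $\K\to\Gamma$. Then $\K\otimes_\Gamma X_1\simeq X\simeq\K\otimes_\Gamma X_2$ as $\K$-modules in $\mathcal{E}$. Composing a functor $D(\K)\to D(\K)$ with $i$ on one side or on the other is given on kernels by the $\Gamma$-linear functors
\[
-\otimes_\Gamma X_1,\ -\otimes_\Gamma X_2:D(\Gamma)\to\mathcal{E}.
\]
These induce $\rho$ and $\ell$. Hence both maps are $H$-linear.

Put $W=\hom_{\mathcal{E}}(X_1,X)=\hom_B(X,X)$. By adjunction there are equivalences of $H$-modules
\[
E\simeq\hom_{\mathcal{E}}(\K\otimes_\Gamma X_1,X)\simeq\hom_\Gamma(\K,W)\simeq\hom_\K(H,W).
\]
Under these the forgetful map $W\to E$ is induced by the augmentation $H\to\K$. Since $\K$ is a field, $\pi_*E=\Hom_\K(\pi_*H,\pi_*W)$. It follows that the image of $\pi_*W$ consists exactly of the elements annihilated by $\pi_{>0}H$.

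The homotopy groups of $\hom_\Gamma(\K,\K)$ lie in degrees $\le0$. In degree zero they are generated over $\pi_0H$ by the identity, so $\ell=\rho$ there. For the element $\gamma$ of Lemma \ref{poset} we have $\ell(\gamma)_\K=\gamma_X\ne0$, while $\rho(\gamma)_\K=0$ because $\Ext^j_\K(\K,\K)=0$. So there is a least $m>0$ such that $\ell-\rho$ is nonzero on $\pi_{-m}$. Choose $\gamma$ in this degree with $(\ell-\rho)(\gamma)\ne0$. For $x\in\pi_{>0}H$ we get
\[
x\cdot(\ell-\rho)(\gamma)=(\ell-\rho)(x\gamma)=0
\]
by minimality of $m$. Hence $(\ell-\rho)(\gamma)$ comes from $\pi_{-m}W$.
\end{proof}

\begin{prop}\label{theta}
There exist a directed algebra $A_1$ which lifts to $\Lambda$, an integer $n\ge2$ and a nonzero morphism of $\K$-kernels
\[
\theta:A_1\to A_1[n]
\]
which is $R$-null and factors through an induced bimodule.
\end{prop}
\begin{proof}
Take the one point extension
\[
A_1=\begin{pmatrix}B&X\\0&\K\end{pmatrix}.
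\]
It is directed. The same matrix with entries $\Lambda[Q]$, $\tilde X$ and $\Lambda$ is a lift to $\Lambda$. Objects of $D(A_1)$ are triples $(V,Y,X\otimes V\to Y)$. The projections $p_\K$ and $p_B$ to $D(\K)$ and $D(B)$ have left adjoints
\[
l_\K(V)=(V,X\otimes V,Id),\qquad l_B(Y)=(0,Y,0),
\]
and there is a cofiber sequence of $\K$-linear functors
\begin{equation}\label{res}
l_B\,i\,p_\K\to l_Bp_B\oplus l_\K p_\K\to Id.
\end{equation}
Apply $\Nat_k(-,Id)$ and use the adjunctions. For $k=\K$ and $k=R$ we obtain compatible fiber sequences
\[
\Nat_k(Id_{A_1},Id_{A_1})\to\Nat_k(Id_B,Id_B)\oplus\Nat_k(Id_\K,Id_\K)\to\Nat_k(i,i),
\]
in which the second map is, up to signs, composition with $i$. For $k=\K$ this is the sequence of D.Happel \cite{Hap}.

Let $\xi$ be as in Lemma \ref{diff}, put $n=m+1$, and let $\theta\in\HH^n(A_1)$ be the image of $\xi$ under the boundary map. The group $\HH^m(B)$ is the $m$-th cohomology of the nerve of $Q$ \cite{GS}, and it vanishes because $Q$ has a greatest element. Also $\HH^m(\K)=0$. So $\theta\ne0$. In the sequence for $k=R$, the classes $\ell(\gamma)$ and $\rho(\gamma)$ both come from the middle term. So $\theta$ is $R$-null.

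By construction $\theta$ factors through the boundary map of (\ref{res}). That map factors through the cone of $l_B\,i\,p_\K\to l_\K p_\K$, which is the functor sending a triple to $(V,0,0)$. Its kernel is $S\otimes eA_1$, where $e$ is the idempotent of the new vertex and $S$ is the simple module at that vertex. This is a direct summand of the induced bimodule $S\otimes A_1$.
\end{proof}

\subsection{The top class of a projective space}

For $d\ge1$ let $P$ be the Beilinson algebra, that is, the opposite of the endomorphism algebra of $\mathcal{O}\oplus\dots\oplus\mathcal{O}(d)$ on $\mathbb{P}^d_\K$. It is directed, and $\Perf(P)\simeq\Perf(\mathbb{P}^d_\K)$. It is also the $\K$-linearization of a finite category $\mathbf{P}$, whose morphisms are the monomials in the coordinates.

For an object $Y$ of a triangulated category, let $\langle Y\rangle_k$ consist of the direct summands of iterated extensions of $k$ finite sums of shifts of $Y$. R.Rouquier \cite{Rou} proved that the dimension of $D^b(\mathbb{P}^d_\K)$ is $d$. In particular this category is not of the form $\langle Y\rangle_d$.

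\begin{prop}\label{omega}
There exist a $P$-bimodule $M_P$ and a nonzero morphism of $\K$-kernels
\[
\omega:P\to M_P[d]
\]
which factors through an induced bimodule and is a composition of $d$ ghosts between $\K$-kernels.
\end{prop}
\begin{proof}
The Serre functor of $P\otimes P^{op}$ sends the diagonal bimodule to $P^*\otimes_PP^*$, which is the kernel of the square of the Serre functor of $P$. Its cohomology is
\[
\bigoplus_{0\le i,j\le d}H^{*+2d}\big(\mathbb{P}^d_\K,\mathcal{O}(j-i-2d-2)\big),
\]
and this is concentrated in degree $-d$. So $P^*\otimes_PP^*=M_P[d]$ for a bimodule $M_P$. Since $P$ is a perfect bimodule, for every $\K$-kernel $G$ there is a natural isomorphism
\[
\Hom(G,M_P[d])\simeq\Hom(P,G)^*.
\]
We have $\Hom(P,P)=\K$. Let $\omega$ correspond to the functional with value $1$ on the identity. Then $\omega$ factors through every nonzero morphism $f:P\to G$: it is enough to choose a functional on $\Hom(P,G)$ with value $1$ on $f$. Taking for $f$ the embedding (\ref{emb}) gives the first assertion. For the second it now suffices to find some nonzero composition of $d$ ghosts starting at $P$.

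For a perfect module $X$ write $X^\vee=\hom_P(X,P)$. Call a kernel decomposable if it is a direct sum of kernels $Y\otimes X^\vee$, with $X$ perfect and $Y\in D(P)$. Call it finite decomposable if moreover the sum is finite and each $Y$ is perfect. Finite decomposable kernels are compact, and every decomposable kernel is a filtered colimit of them. Starting from $G_0=P$, define
\[
G_{i+1}=\cone\Big(\bigoplus_XG_i(X)\otimes X^\vee\to G_i\Big),
\]
where $X$ runs over the isomorphism classes of perfect modules and the map is evaluation. This map has a section after it is applied to any perfect module. Hence $G_i\to G_{i+1}$ is a ghost.

Suppose that $P\to G_d$ is zero. Then $P$ is a retract of the fiber of this map, which has a filtration with $d$ decomposable graded pieces. We claim that a morphism from a compact kernel $C$ to a kernel $F$ with $k$ decomposable graded pieces factors through a kernel with $k$ finite decomposable graded pieces. This is clear for $k=0$. For $k>0$, let $F'\to F\to E$ be the cofiber sequence in which $E$ is the last piece. The map $C\to E$ factors through a finite decomposable kernel $E_0$. The kernel $C'=\fib(C\to E_0)$ is compact, so by induction the induced map $C'\to F'$ factors through a kernel $F_0'$ with $k-1$ finite decomposable pieces. Then $C\to F$ factors through the pushout $C\sqcup_{C'}F'_0$, which is an extension of $E_0$ by $F_0'$. This proves the claim.

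So $P$ is a retract of a kernel with $d$ finite decomposable pieces. Let $Y$ be the direct sum of the finitely many left modules which occur in these pieces. Applying the kernel to an arbitrary perfect module, we find $h(\Perf(P))=\langle Y\rangle_d$. This contradicts Rouquier's theorem.
\end{proof}

\subsection{A kernel which exists over $R$ and not over $\Lambda$}

Let $A_1$ and $\theta$ be as in Proposition \ref{theta}. Let $r$ be the number of terms in a minimal projective resolution of the bimodule $A_1$. Take $d=2r$ in Proposition \ref{omega} and set
\[
A=A_1\otimes P,\qquad M=A_1\otimes M_P,\qquad N=n+d.
\]
The algebra $A$ is directed. It lifts to $\Lambda$, because $A_1$ does and $P=\K[\mathbf{P}]$. By the K\"unneth formula, the morphism of $\K$-kernels
\[
\zeta=\theta\otimes\omega:A\to M[N]
\]
is nonzero. We factor it in two ways.

\begin{lem}\label{two}
The morphism $\zeta$ has the following factorizations in $\K$-kernels:
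\begin{enumerate}
\item $A\xrightarrow{a}J\xrightarrow{b}M[N]$, where $J$ is an induced bimodule and $a$ is injective.
\item $A\xrightarrow{g_1}G_1\xrightarrow{g_2}G_2\xrightarrow{t}M[N]$, where $G_2=M[d]$, the morphisms $g_1$ and $g_2$ are ghosts, and $t$ is $R$-null.
\end{enumerate}
\end{lem}
\begin{proof}
Both $\theta$ and $\omega$ factor through induced bimodules, and a tensor product of induced bimodules is induced. To make $a$ injective, add the embedding (\ref{emb}) as a further component, and let $b$ be zero on the new summand. This gives (1).

For (2), write $\zeta=t\circ(Id_{A_1}\otimes\omega)$ with $t=\theta\otimes Id_{M_P[d]}$. Under the identification $D(A)=\Fun(\mathbf{P},D(A_1))$, the transformation $\theta\otimes Id_P$ is $\theta$ applied pointwise, so it is $R$-null. The morphism $t$ is obtained from it by composing with the functor $M[d]$, so $t$ is $R$-null as well.

Let $\omega=\nu_{2r}\cdots\nu_1$ be a composition of ghosts. Each $Id_{A_1}\otimes\nu_i$ vanishes on modules of the form $A_1e\otimes X$, with $e$ an idempotent and $X\in\Perf(P)$. The terms of the projective resolution of $A_1$ are finite sums of bimodules $A_1e\otimes e'A_1$. Tensor this resolution over $A_1$ with a perfect $A$-module $Z$. We see that $Z$ has a filtration with $r$ graded pieces, each a finite sum of shifts of modules $A_1e\otimes e'Z$. By Lemma \ref{ghost}, the morphisms
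\[
g_1=Id_{A_1}\otimes(\nu_r\cdots\nu_1),\qquad g_2=Id_{A_1}\otimes(\nu_{2r}\cdots\nu_{r+1})
\]
are ghosts.
\end{proof}

We can now define $\Phi$. Let $L$ be the cokernel of $a$, and put $C_1=\cone(tg_2)$ and $C_2=\cone(t)$. A homotopy between the two factorizations of $\zeta$ gives a diagram of $\K$-kernels whose rows are cofiber sequences:
\[
\begin{array}{ccccccc}
A&\xrightarrow{\ a\ }&J&\xrightarrow{\ q\ }&L&\longrightarrow&A[1]\\[1mm]
\big\downarrow\rlap{$\scriptstyle g_1$}&&\big\downarrow\rlap{$\scriptstyle b$}&&\big\downarrow\rlap{$\scriptstyle w_1$}&&\big\downarrow\rlap{$\scriptstyle g_1[1]$}\\[1mm]
G_1&\xrightarrow{tg_2}&M[N]&\longrightarrow&C_1&\longrightarrow&G_1[1]\\[1mm]
\big\downarrow\rlap{$\scriptstyle g_2$}&&\big\|&&\big\downarrow\rlap{$\scriptstyle w_2$}&&\big\downarrow\rlap{$\scriptstyle g_2[1]$}\\[1mm]
G_2&\xrightarrow{\ t\ }&M[N]&\longrightarrow&C_2&\longrightarrow&G_2[1]
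\end{array}
\]
Since $t$ is $R$-null, the map $M[N]\to C_2$ has a retraction $s:C_2\to M[N]$ in $R$-kernels. Define
\begin{equation}\label{Phi}
c=sw_2w_1:L\to M[N],\qquad\Phi=\fib(c).
\end{equation}
The $R$-kernel $\Phi$ has two cohomology bimodules, namely $H^0=L$ and $H^{1-N}=M$. Its $k$-invariant is $c$, and $cq=b$ as morphisms of $R$-kernels.

\begin{prop}\label{good}
There are morphisms $\Psi_1\to\Psi_2\to\Phi$ which satisfy the hypotheses of Proposition \ref{linear}, and such that $\Psi_2$ has finite dimensional total cohomology.
\end{prop}
\begin{proof}
Put $\Psi_1=\fib(w_1)$ and $\Psi_2=\fib(w_2w_1)$, and let $u:\Psi_1\to\Psi_2$ and $v:\Psi_2\to\Phi$ be the induced maps. Then $u$ is a morphism of $\K$-kernels, and $\Psi_2$ is built from $L$ and two shifts of $M$. We have
\[
\cone(vu)=\fib(sw_2),\qquad\cone(v)=\fib(s).
\]
The maps $sw_2$ and $s$ are retractions of $M[N]\to C_1$ and $M[N]\to C_2$. Hence the projections $C_i\to G_i[1]$ identify these two fibers with $G_1[1]$ and $G_2[1]$. Under this identification $\cone(vu)\to\cone(v)$ is $g_2[1]$, and $\Phi\to\cone(vu)$ is the composition
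\[
\Phi\to L\to A[1]\xrightarrow{g_1[1]}G_1[1].
\]
Both are ghosts.
\end{proof}

We write $\bar c\in\Ext^N_A(L,M)$ for the class obtained from $c$ by forgetting the right action of $A$.

\begin{prop}\label{bad}
There is no $\Lambda$-kernel $W$ on $A$ whose only nonzero cohomology bimodules are $H^0(W)=L$ and $H^{1-N}(W)=M$, and whose $k$-invariant as a left $A$-module is $\bar c$.
\end{prop}
\begin{proof}
Let $\tilde A$ be a lift of $A$ to $\Lambda$. The map $\tilde A\to A$ gives a map of rings
\[
A\otimes A^{op}\simeq A\otimes_\Lambda\tilde A^{op}\to A\otimes_\Lambda A^{op}.
\]
It is the identity on the left factor $A$, and it is a section of the canonical map $A\otimes_\Lambda A^{op}\to A\otimes A^{op}$. So restriction along it turns $W$ into a $\K$-kernel with the same underlying left module and the same cohomology bimodules. Let $c':L\to M[N]$ be the $k$-invariant of this $\K$-kernel.

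The morphisms of $\K$-kernels $c'q$ and $b$ agree as morphisms of left modules, where both are equal to $\bar cq$. But $J=Y\otimes A$ is induced, so
\[
\Ext^N_{A\otimes A^{op}}(J,M)=\Ext^N_A(Y,M),
\]
and a morphism of $\K$-kernels out of $J$ is determined by its underlying morphism of left modules. Hence $b=c'q$ in $\K$-kernels. This gives $\zeta=ba=c'qa=0$, a contradiction.
\end{proof}

\newpage
\section{Comparison of enhancements over a field}

We first list cases in which $(\ast)$ holds. We then treat the fields algebraic over $\Q$, and finally prove the main theorem.

\subsection{Classes in topological Hochschild homology}

We recall what we need from B\"okstedt's computation of $\THH(\F_p)$; see \cite{Bo} and \cite[\S5]{AR}. Let $\mathcal{A}$ be the mod $p$ Steenrod algebra, $\mathcal{A}_*=\pi_*(\F_p\otimes_\Sp\F_p)$ its dual, and $Q_j\in\mathcal{A}$ the Milnor primitive of degree $2p^j-1$. Then
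\[
\THH_*(\F_p)=\F_p[\sigma],\qquad\deg(\sigma)=2.
\]
The spectrum $\THH(\F_p)$ is the bar construction of the augmented $\F_p$-algebra $\F_p\otimes_\Sp\F_p$. The associated suspension map kills decomposable elements of $\mathcal{A}_*$. The space of indecomposables in degree $2p^j-1$ is one dimensional, and its suspension is spanned by $\sigma^{p^j}$.

\begin{prop}\label{cases}
Condition $(\ast)$ holds in each of the following cases:
\begin{enumerate}
\item $\K$ has characteristic zero, $R$ is $\Sp$ or $\Z$, and $\Lambda$ is an ordinary ring whose image in $\K$ contains an element transcendental over $\Q$.
\item $\K$ has characteristic $p$, $R=\Z$ and $\Lambda=\F_p$.
\item $\K$ has characteristic $p$, $\Lambda=\Sp_m$ with $m\ge0$, and $R$ is either $\Sp$ or $\Sp_{m'}$ with $m'$ large enough in terms of $m$ and $p$.
\end{enumerate}
\end{prop}
\begin{proof}
In case (1), the map in degree one is the map of K\"ahler differentials from $\pi_0(\K\otimes_\Lambda\Omega^1_{\Lambda/\Z})$ to $\Omega^1_{\K/\Q}$. It is nonzero, since $dx\ne0$ for transcendental $x$.

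Let $\K$ have characteristic $p$. For $R=\Sp$ and $R=\Z$ the map
\[
\THH_*(\F_p/R)\to\THH_*(\K/R)
\]
is injective. Indeed, for a finite field this holds by \'etale base change. In general $\K$ is the filtered union of its finitely generated subrings, each of which maps to a finite field, and $\THH$ commutes with filtered colimits. So for these $R$ we may assume $\K=\F_p$.

The map $\F_p\otimes_\Sp\F_p\to\F_p\otimes_\Z\F_p$ is bijective on $\pi_0$ and $\pi_1$. So it induces a bijection on $\pi_2$ of the bar constructions, and the image of $\sigma$ is nonzero. This is (2).

Consider (3) with $R=\Sp$. The spectrum $\THH(\Lambda;\F_p)$ is the bar construction of $\F_p\otimes_\Sp\Lambda$, and the suspension map is natural. So it is enough to show that, for some $j$, the image of $H_*(\Lambda;\F_p)$ in $\mathcal{A}_*$ contains an indecomposable element of degree $2p^j-1$. An element which pairs nontrivially with the primitive $Q_j$ is indecomposable. Thus it is enough to show that $Q_j\iota\ne0$ for some $j$, where $\iota\in H^0(\Lambda;\F_p)$ is the class of the map $\Lambda\to\F_p$.

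For $\Lambda=\Z$ we have $H^*(\Lambda;\F_p)=\mathcal{A}/\mathcal{A}Q_0$, and we can take $j=1$. For general $m$, the spectrum $\Sp_m$ is built from finitely many shifts of $\Z$ by cofiber sequences. The ring $\mathcal{A}$ is coherent, being the union of the finite sub-Hopf algebras $\mathcal{A}(k)$, over each of which it is free \cite{Mar}. So $H^*(\Lambda;\F_p)$ is finitely presented. Hence, for some $k$ and some $\mathcal{A}(k)$-module $E$,
\[
H^*(\Lambda;\F_p)=\mathcal{A}\otimes_{\mathcal{A}(k)}E,\qquad\iota=1\otimes\iota_0.
\]
For large $j$, the element $Q_j$ commutes up to sign with the generators of $\mathcal{A}(k)$, by Milnor's commutation formula, and its degree exceeds the top degree of $\mathcal{A}(k)$. Then $\mathcal{B}=\mathcal{A}(k)\oplus Q_j\mathcal{A}(k)$ is a sub-Hopf algebra of $\mathcal{A}$. By the Milnor-Moore theorem $\mathcal{A}$ is free over $\mathcal{B}$, and $\mathcal{B}$ is free over $\mathcal{A}(k)$, with basis $1,Q_j$. Therefore $Q_j\iota=Q_j\otimes\iota_0\ne0$.

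Finally, $\THH(\K/\Sp)\to\THH(\K/\Sp_{m'})$ is bijective on homotopy groups in degrees $\le m'$. So (3) also holds for $R=\Sp_{m'}$ whenever $m'\ge2p^j$.
\end{proof}

\subsection{Fields of algebraic numbers}

The next proposition is well known for $\K=\Q$.

\begin{prop}\label{alg}
Let $\K$ be algebraic over $\Q$. Every $\K$-linear topological triangulated category has an enhancement over $\K$.
\end{prop}
\begin{proof}
Let $\C$ be a small stable $\infty$-category with a $\K$-linear structure on $h(\C)$. Its mapping spectra are rational, so $\operatorname{Ind}(\C)$ is tensored over $D(\Q)$. The $\K$-modules in $\operatorname{Ind}(\C)$ form a presentable $\infty$-category tensored over $D(\K)$. Let $\C'$ be the full subcategory of modules whose underlying object $X$ lies in $\C$, and for which the induced map $\K\to\Hom(X,X)$ is the given one. It suffices to show that the forgetful functor $\C'\to\C$ is an equivalence.

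Put $\Gamma=\K\otimes_\Q\K$. The multiplication $\Gamma\to\K$ is the localization which inverts the separability idempotents of the finite subextensions of $\K$. Hence
\[
\hom_\Gamma(\K,E)\simeq E
\]
for every $E\in D(\Gamma)$ whose homotopy groups are symmetric $\K$-bimodules. For $X,Y\in\C'$ this applies to $E=\hom_\C(X,Y)$, and the left side is then the spectrum of module maps. So the functor is fully faithful.

For essential surjectivity we must lift $\K\to\Hom(X,X)$ to a map of associative $\Q$-algebras $\K\to\tau_{\ge0}\hom(X,X)$. The Postnikov tower of the target consists of square zero extensions \cite[\S7.4.1]{HA}. The successive obstructions lie in the groups $\Ext^{j+2}_\Gamma(\K,\pi_j\hom(X,X))$ for $j\ge1$. These vanish by the same formula.
\end{proof}

\subsection{Stable $\infty$-categories need not give dg-categories}

\begin{thm}\label{main}
Let $\K$ be a field and let $R\to\K\leftarrow\Lambda$ be maps from base rings. Assume that
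\[
\THH_j(\Lambda;\K)\to\THH_j(\K/R)
\]
is nonzero for some $j>0$. Then there is a proper $\K$-linear triangulated category $\T$ with a full exceptional collection, which has an enhancement over $R$ and has no enhancement over $\Lambda$. Moreover, $\T$ admits a faithful exact functor, not necessarily $\K$-linear, to the bounded derived category of a smooth projective variety over $\K$.
\end{thm}
\begin{proof}
Let $\Phi$ be the $R$-kernel (\ref{Phi}), and put
\[
\T=h(\C_\Phi).
\]
By Propositions \ref{good} and \ref{linear} this category is $\K$-linear, and $\C_\Phi$ is an enhancement over $R$. It has a semiorthogonal decomposition into two copies of $h(\Perf(A))$, each with its usual $\K$-linear structure. So it has a full exceptional collection. It is proper by (\ref{hom}), since $\Phi$ has finite dimensional cohomology.

By Proposition \ref{linear} there is a faithful exact functor $\T\to h(\C_{\Psi_2})$. The target is proper, has a full exceptional collection and has an enhancement over $\K$. By a theorem of D.Orlov \cite[Theorem 5.8]{Orl}, any such category embeds, together with its enhancement, as an admissible subcategory in the derived category of a smooth projective variety. This proves the last assertion.

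Suppose now that $\T$ has an enhancement $\mathcal{D}$ over $\Lambda$, and identify $\T$ with $h(\mathcal{D})$. The functor $\Phi$ preserves $\Perf(A)$, so $\T$ contains the objects
\[
U=(0,A,0),\qquad V=(A,\Phi(A),Id).
\]
For $Z=(X,Y,f)$, formula (\ref{hom}) gives natural isomorphisms
\[
\Hom_\T(U,Z[j])=H^j(Y),\qquad\Hom_\T(V,Z[j])=H^j(X).
\]
In particular, the $\Lambda$-algebras $\hom_{\mathcal{D}}(U,U)$ and $\hom_{\mathcal{D}}(V,V)$ have homotopy only in degree zero. Such an algebra is determined by its $\pi_0$ as a $\pi_0\Lambda$-algebra. Since the two projections are $\K$-linear, both algebras are $A^{op}$, with the $\Lambda$-algebra structure given by $\Lambda\to\K$. Therefore
\[
W=\hom_{\mathcal{D}}(U,V)
\]
is a $\Lambda$-kernel on $A$. Its cohomology bimodules can be computed in $\T$, so they are those of $\Phi$. We will show that its $k$-invariant as a left module is $\bar c$.

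Consider the exact functor
\[
F:h(\Perf(A))\to h(D(A)),\qquad Y\mapsto\hom_{\mathcal{D}}\big(U,(0,Y,0)\big).
\]
The canonical morphism $(0,\Phi(A),0)\to V$ induces an isomorphism of left modules $F(\Phi(A))\simeq W$. There are natural isomorphisms of $A$-modules $H^j(F(Y))\simeq H^j(Y)$, compatible with shifts. So $F$ preserves the standard $t$-structures, and it is isomorphic to the identity on finite dimensional modules.

A short exact sequence of modules extends to a distinguished triangle in only one way. Hence $F$ acts as the identity on the groups $\Ext^1_A$ between finite dimensional modules. Every class in $\Ext^N_A(L,M)$ is a composition of $N$ classes of degree one between such modules, so $F$ acts as the identity on this group too. Now apply $F$ to the triangle
\[
M[N-1]\to\Phi(A)\to L\xrightarrow{\ \bar c\ }M[N].
\]
We find that the left module $W$ has $k$-invariant $\bar c$. This contradicts Proposition \ref{bad}.
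\end{proof}

In the next two corollaries, every category which is asserted to exist can be taken with the additional properties listed in Theorem \ref{main}.

\begin{cor}\label{charp}
Let $\K$ be a field of characteristic $p>0$.
\begin{enumerate}
\item There is a $\K$-linear topological triangulated category which is not algebraic. It is thus not equivalent to $H^0$ of a pretriangulated dg-category over any commutative ring.
\item For every $m\ge0$ there are $m'>m$ and a $\K$-linear triangulated category which has an enhancement over $\Sp_{m'}$ and none over $\Sp_m$.
\end{enumerate}
\end{cor}
\begin{proof}
Combine Theorem \ref{main} with Proposition \ref{cases}(3). For (1), take $R=\Sp$ and $\Lambda=\Sp_0=\Z$, and note that a dg-category over any ring is also one over $\Z$.
\end{proof}

An enhancement over $\Sp_m$ is also one over $\Sp_{m+1}$. So the $\K$-linear categories with an enhancement over $\Sp_m$ form an increasing sequence of classes of topological categories, which starts with the algebraic ones. By (2) this sequence never stabilizes. Note also that every triangulated category linear over a field has infinite $n$-order for all $n$. So by (1), the invariants of \cite{Sch2} do not characterize the algebraic categories among the topological ones.

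\begin{cor}\label{class}
Let $\Lambda\to\K$ be a homomorphism from a commutative ring to a field. The following are equivalent:
\begin{enumerate}
\item Every $\K$-linear topological triangulated category is $\Lambda$-linearly equivalent to $H^0$ of a pretriangulated dg-category over $\Lambda$.
\item $\K$ has characteristic zero and the image of $\Lambda$ is algebraic over $\Q$.
\end{enumerate}
Moreover, if $\K$ is not an algebraic extension of $\Q$, then there is a $\K$-linear algebraic triangulated category with no enhancement over $\K$.
\end{cor}
\begin{proof}
If (2) holds, apply Proposition \ref{alg} and Remark \ref{dg} to the subfield of $\K$ generated by the image of $\Lambda$. If $\K$ has positive characteristic, then (1) fails by Corollary \ref{charp}. If $\K$ has characteristic zero and the image of $\Lambda$ contains a transcendental element, then (1) fails by Theorem \ref{main} and Proposition \ref{cases}(1).

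For the last statement take $R=\Z$. In characteristic zero use Proposition \ref{cases}(1) with $\Lambda=\K$. In characteristic $p$ use Proposition \ref{cases}(2), and note that an enhancement over $\K$ would be one over $\F_p$.
\end{proof}

The same construction separates the two kinds of lifts of an exact functor.

\begin{cor}\label{functor}
Let $\K$ be a field of positive characteristic. There exist a smooth projective variety $S$ over $\K$ and an exact endofunctor of the stable $\infty$-category $\Perf(S)$ with the following properties. The induced endofunctor of $D^b(S)$ is $\K$-linear, and it is not isomorphic to a functor induced by a quasi-functor of dg-categories, even one which is only $\Z$-linear.
\end{cor}
\begin{proof}
Construct $A$ and $\Phi$ for $R=\Sp$ and $\Lambda=\Z$. By \cite[Theorem 5.8]{Orl} there is a fully faithful $\K$-linear functor $I:\Perf(A)\to\Perf(S)$, for some smooth projective $S$, with a right adjoint $I^!$. The functor $I\Phi I^!$ is $\K$-linear on $D^b(S)$ by Proposition \ref{linear}(3). Suppose that it is isomorphic to the functor induced by a $\Z$-linear quasi-functor $G$. Then $I^!GI$ is given by a $\Z$-kernel $W$, and $W(X)\simeq\Phi(X)$ naturally in $X\in h(\Perf(A))$. For $X=A$ this is an isomorphism of left modules which respects the right action of $A$ on cohomology. This contradicts Proposition \ref{bad}.
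\end{proof}

\end{document}
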